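# Absolutely minimal Lipschitz extensions exist between all Hilbert spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lipschitz map from a closed subset of a Hilbert space into a Hilbert space has an absolutely minimal Lipschitz extension. This answers a question of Naor and Sheffield, which to our knowledge was open even for maps from $\mathbb R^2$ to $\mathbb R^2$. We also obtain vectorial absolute minimizers of the $L^\infty$ operator norm of the gradient, for arbitrary Lipschitz boundary data.

## 1. Introduction

Let $H,K$ be real Hilbert spaces, let $Y\subset H$ be closed, and let $f:Y\to K$ be Lipschitz. Write $\operatorname{Lip}(u,S)$ for the Lipschitz constant of $u$ on $S$. By Kirszbraun's theorem [11], $f$ extends to $H$ with the same constant. A Lipschitz extension $u$ is *absolutely minimal* (an AMLE) if
$$\operatorname{Lip}(u,U)=\operatorname{Lip}(u,\partial U)\qquad\text{for every open }U\subset H\setminus Y.\tag{1}$$
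Equivalently, no modification of $u$ on such a set $U$ lowers its Lipschitz constant there. Naor and Sheffield [14, Question 2] asked whether an AMLE exists for all $H,K,Y,f$.

### Previous results

- For real-valued functions, existence is due to Aronsson [2] and uniqueness on bounded domains to Jensen [8]. Length spaces were treated in [9, 12, 15].
- Naor and Sheffield [14] proved existence and uniqueness for maps from locally compact length spaces into metric trees.
- For Euclidean targets, Sheffield and Smart [16] introduced lexicographically optimal ("tight") extensions. They proved existence and uniqueness on finite graphs, characterized certain smooth tight maps, and showed that AMLEs need not be unique.
- The best general existence theorem we know for Hilbert targets is due to Hirn and Le Gruyer [7]. For finite-dimensional $H$ it gives *quasi*-AMLEs on compact sets. These satisfy a weakened form of (1), with an additive error, when $U$ is a union of boundedly many balls with radii bounded below.

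In June 2026, Moser [13, §2] wrote of the vector-valued problem: "It is not known if absolute minimisers exist, except in some special cases."

### New results

**Theorem 1.** Let $H,K$ be any real Hilbert spaces, $Y\subset H$ nonempty and closed, and $C\subset K$ closed and convex. Every Lipschitz map $f:Y\to C$ has an AMLE $u:H\to C$ with $\operatorname{Lip}(u,H)=\operatorname{Lip}(f,Y)$.

No separability, boundedness or regularity is assumed, and (1) includes unbounded sets $U$.

**Theorem 2.** Let $n,m\ge2$, let $\Omega\subsetneq\mathbb R^n$ be open, and let $g:\mathbb R^n\to\mathbb R^m$ be Lipschitz. There is a Lipschitz map $u$, equal to $g$ outside $\Omega$, such that
$$\|Du\|_{L^\infty(U)}\le\|Dv\|_{L^\infty(U)}$$
for every open $U\subset\Omega$ and every Lipschitz $v$ equal to $u$ outside $U$. Here matrices carry the operator norm.

**Theorem 3.** Suppose $\dim H\ge2$ and the closed convex set $C$ is not contained in a line. Let $\Omega\subsetneq H$ be nonempty, open and connected, and let $f:\partial\Omega\to C$ have Lipschitz constant $\Lambda$. Every $\Lambda$-Lipschitz extension $\overline\Omega\to C$ is a limit, uniformly on bounded sets, of $\Lambda$-Lipschitz extensions $u:\overline\Omega\to C$ satisfying
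$$\operatorname{Lip}(u,\partial U)=\Lambda\qquad\text{for every nonempty open }U\subset\Omega.$$

In this setting AMLEs are therefore dense among Kirszbraun extensions, in sharp contrast with Jensen's uniqueness theorem. Our extensions are not canonical. We do not settle the existence of tight extensions, or of absolute minimizers for the Hilbert–Schmidt norm.

### Method and credit

In §3 we use the exponential loss from the study of lexicographic optimization by Abernethy, Schapire and Syed [1]. They show that minimizing the exponential loss $\sum_{i\le N}e^{-cx_i}$ performs each round of lexicographic optimization with error at most $(\log N)/c$. They also show that non-polyhedral convex problems can be unstable: an arbitrarily small tolerance in the first rounds can change later components by a fixed amount.

Our proof has two steps, and no result of [1] is needed as a black box.

1. The exponential loss carries out the first round. It produces one extension that has slack wherever any extension does (§§3–4).
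2. The second step resembles the instability above. Arbitrarily small perturbations of this extension raise the Lipschitz constant on every boundary to the top value (§§5–6).

In finite dimensions, extensions with maximal slack were obtained by countable averaging by Guéritaud and Kassel [6] and by Kirchheim, Spadaro and Székelyhidi [10]. That argument suffices in separable spaces, and the estimate of §3 removes separability. Its reversible-chain computation is in the spirit of Ball [5].

The perturbations are a form of Nash–Gromov corrugation. Related constructions give length-preserving extensions [10] and extensions with prescribed local Lipschitz constant [4]. Here we must control boundaries of arbitrary open sets, which we do with two-dimensional ribbons.

## 2. Conventions

We use Kirszbraun's theorem in this form: a Lipschitz map from any subset of $H$ into a closed convex set $C\subset K$ extends to a map $H\to C$ with the same constant. It follows from the usual form by nearest-point projection onto $C$.

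Balls $B(x,r)$ are open. For a map $v$ defined on $S$, put
$$Lv(x)=\inf_{r>0}\operatorname{Lip}(v,S\cap B(x,r)).$$
This function is upper semicontinuous. If $Lv\le\lambda$ on a convex set, then $v$ is $\lambda$-Lipschitz on that set.

**Lemma 4 (gluing).** Let $v$ be continuous on $S\subset H$ and let $O\subset H$ be open. Suppose that $S$ is convex or that $\overline O\subset S$. If $v$ is $\lambda$-Lipschitz on $S\setminus O$ and $Lv\le\lambda$ on $S\cap O$, then $v$ is $\lambda$-Lipschitz on $S$.

*Proof.* Let $x,x'\in S$. If $[x,x']\subset O$, use the local bound. Otherwise cut the segment at its first and last points outside $O$. These lie in $S\setminus O$. Use the Lipschitz bound between them, and use the local bound and continuity on the two end pieces. ∎

## 3. Uniform slack from the exponential loss

The next proposition says that points which can be given slack one at a time can be given slack simultaneously. The loss does not depend on the number of points or on the dimensions.

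**Proposition 5.** Let $Y\subset H$ be nonempty and let $f:Y\to C$ be $1$-Lipschitz. Let $A\subset H$ have diameter at most $R$, and let $0<\eta\le R$. Suppose that for each $x\in A$ there is $p_x\in K$ with
$$|p_x-f(y)|\le|x-y|-\eta\qquad(y\in Y).\tag{2}$$
Then $f$ has a $1$-Lipschitz extension $u:H\to C$ with
$$\operatorname{Lip}(u,A)^2\le1-\frac{(\eta/R)^4}{1600}.$$

*Proof.* Rescale so that $R=1$, and put $\theta=\eta^4/1600$. By (2), $\operatorname{dist}(A,Y)\ge\eta$. By Kirszbraun's theorem and projection onto $C$, it suffices to find $u:A\to K$ with
$$|u(x)-u(x')|^2\le(1-\theta)|x-x'|^2,\qquad |u(x)-f(y)|\le|x-y|\tag{3}$$
for $x,x'\in A$ and $y\in Y$. These constraints are weakly closed and confine each $u(x)$ to a weakly compact ball. By Tychonoff's theorem we may assume that $A$ and $Y$ are finite and nonempty.

**Step 1: the loss.** Call the pairs $\{x,x'\}\subset A$ with $x\ne x'$ *inner edges*, and set $\ell_{xx'}=|x-x'|^2$. Call the pairs $\{x,y\}$ with $x\in A$, $y\in Y$ *outer edges*, and set $\ell_{xy}=|x-y|$. Let $N$ be the number of edges. Below, $x$ ranges over $A$, the letters $y,y'$ over $Y$, and $z$ over $A\cup Y$.

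For a map $u:A\cup Y\to\operatorname{span}f(Y)$ extending $f$, define
$$m_{xz}=\frac{|x-z|^2-|u(x)-u(z)|^2}{\ell_{xz}},\qquad \Phi_c(u)=\sum_e\exp(-c\,m_e).$$
For $c>0$ this is a coercive function of finitely many real variables. Let $u$ minimize it, and put
$$\pi_e=\frac{\exp(-c\,m_e)}{\Phi_c(u)},\qquad w_e=\frac{\pi_e}{\ell_e},\qquad \mu=\sum_e\pi_em_e,\qquad \beta=\sum_{e\text{ outer}}\pi_e,\qquad \tau=\frac{\log N}{c}.$$
The entropy of $\pi$ equals $c\mu+\log\Phi_c(u)$ and is at most $\log N$. Since $\log\Phi_c(u)\ge-c\,m_e$, we get
$$m_e\ge\mu-\tau\qquad\text{for every edge }e.\tag{4}$$
We will bound $\mu$ from below.

**Step 2: harmonicity.** Call a map $g$ on $A\cup Y$ *harmonic* if $\sum_z w_{xz}(g(z)-g(x))=0$ for all $x\in A$. The first-order condition for $\Phi_c$ says that $u$ is harmonic. All weights are positive, so each map on $Y$ has a unique harmonic extension
$$g(x)=\sum_y\nu_x(y)g(y).$$
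Here $\nu_x$ is the hitting distribution on $Y$ of the weighted random walk started at $x$.

Let $\mathcal E(g)=\sum_{\{x,z\}}w_{xz}|g(x)-g(z)|^2$, summed over edges, and split it as $\mathcal E_{\rm in}+\mathcal E_{\rm out}$. Put
$$b_x=\sum_yw_{xy},\qquad \operatorname{Var}_x(g)=\sum_y\nu_x(y)|g(y)-g(x)|^2.$$
For every scalar function $\phi$, cancellation along inner edges gives
$$\sum_{x,z}w_{xz}(\phi(z)-\phi(x))=\sum_{x,y}w_{xy}(\phi(y)-\phi(x)).$$
Taking $\phi$ harmonic with arbitrary values on $Y$ yields
$$\sum_xb_x\nu_x(y)=\sum_xw_{xy}.\tag{5}$$
Taking $\phi=|g|^2$ with $g$ harmonic, and using (5), yields
$$\sum_xb_x\operatorname{Var}_x(g)=2\mathcal E_{\rm in}(g)+\mathcal E_{\rm out}(g).\tag{6}$$
Now $\sum_y\nu_x(y)|g(y)-p|^2=\operatorname{Var}_x(g)+|g(x)-p|^2$ for every $p$. So (6) gives, for harmonic $g$,
$$2\mathcal E(g)=\sum_{x,y,y'}w_{xy'}\,\nu_x(y)\,|g(y)-g(y')|^2.\tag{7}$$

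Let $\iota:A\cup Y\to H$ be the inclusion, let $h$ be the harmonic extension of $\iota|_Y$, and put $d=\iota-h$. Since $f$ is $1$-Lipschitz, (7) gives $\mathcal E(u)\le\mathcal E(h)$. Since $d$ vanishes on $Y$, we have $\mathcal E(\iota)=\mathcal E(h)+\mathcal E(d)$. Hence
$$\mu=\mathcal E(\iota)-\mathcal E(u)=\mathcal E(d)+\big[\mathcal E(h)-\mathcal E(u)\big]\ge\mathcal E(d)\ge0.\tag{8}$$
By (4), every $m_e$ is at least $-\tau$. Therefore
$$\mathcal E_{\rm in}(\iota)-\mathcal E_{\rm in}(u)=\sum_{e\text{ inner}}\pi_em_e\le\mu+\tau.\tag{9}$$
Note also that $\mathcal E_{\rm in}(\iota)=1-\beta$.

**Step 3: the outer edges carry substantial weight.** Fix $x_0\in A$. Take the inner product of the harmonicity equation for $u$ at $x$ with $u(x)-u(x_0)$, and sum over $x$. This gives
$$\mathcal E_{\rm in}(u)=\sum_{x,y}w_{xy}\langle f(y)-u(x),\,u(x)-u(x_0)\rangle.$$
From $m_e\ge-\tau$ we get $|u(x)-u(x_0)|^2\le1+\tau$ and $|f(y)-u(x)|^2\le(1+\tau/\eta)|x-y|^2$. Thus $\mathcal E_{\rm in}(u)\le(1+\tau/\eta)\beta$. Together with (9), this gives
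$$1-\mu-\tau\le(2+\tau/\eta)\beta.\tag{10}$$

**Step 4: using the individual slack.** Consider
$$S=\sum_{x,y}b_x\nu_x(y)\big(|x-y|^2-|p_x-f(y)|^2\big).$$
Put $\rho(y)=\max_{x\in A}|x-y|$. For each $x\in A$ we have $\rho(y)\le|x-y|+1\le2|x-y|/\eta$. By (2), the bracket in $S$ is at least $\eta|x-y|\ge\eta^2\rho(y)/2$. So (5) gives
$$S\ge\frac{\eta^2}{2}\sum_{x,y}w_{xy}\rho(y)\ge\frac{\eta^2\beta}{2}.$$
On the other hand, (6) and (8) give
$$S\le\sum_xb_x\big(|d(x)|^2+\operatorname{Var}_x(h)-\operatorname{Var}_x(u)\big)\le\mu+\mathcal E_{\rm in}(h)-\mathcal E_{\rm in}(u).$$
Since $h=\iota-d$, $\mathcal E_{\rm in}(\iota)\le1$ and $\mathcal E_{\rm in}(d)\le\mu$, we have $\mathcal E_{\rm in}(h)\le\mathcal E_{\rm in}(\iota)+2\sqrt\mu+\mu$. Using (9), we conclude that
$$\eta^2\beta/2\le3\mu+2\sqrt\mu+\tau.\tag{11}$$

Let $c\to\infty$. The quantities $u,\mu,\beta$ stay bounded, so we may pass to a subsequential limit. In the limit, (4), (10) and (11) hold with $\tau=0$. If $\mu\le1/2$, then (10) gives $\beta\ge1/4$, and (11) gives $\eta^2/8\le5\sqrt\mu$. So $\mu\ge\theta$ in every case. By (4), $m_e\ge\theta$ for all edges, which implies (3). ∎

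## 4. The free set

Throughout §§4–6, assume that $\dim H\ge2$, that $C$ is not contained in a line, and that $\Omega\subsetneq H$ is nonempty, open and connected. Fix $f:\partial\Omega\to C$, and assume that the convex set
$$\mathcal X=\{v:\overline\Omega\to C\text{ continuous}:\ v|_{\partial\Omega}=f,\ Lv\le1\text{ on }\Omega\}$$
is nonempty. We record three facts.

- If $f$ is $1$-Lipschitz, then $\mathcal X$ is the set of its $1$-Lipschitz extensions, by Lemma 4.
- Let $v\in\mathcal X$ and let $U\subset\Omega$ be open. Replacing $v$ on $\overline U$ by a $1$-Lipschitz $C$-valued map with the same values on $\partial U$ gives another member of $\mathcal X$. This follows from Lemma 4 applied on balls in $\Omega$.
- Following a segment from $x$ to its first point on $\partial\Omega$ shows that
$$|v(x)-v'(x)|\le2\operatorname{dist}(x,\partial\Omega)\qquad(v,v'\in\mathcal X).\tag{12}$$

Define the open sets
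$$F(v)=\{x\in\Omega:Lv(x)<1\},\qquad F=\bigcup_{v\in\mathcal X}F(v).$$
We call $F$ the *free set*, and call $v\in\mathcal X$ *loose* if $F(v)=F$.

**Lemma 6.** A loose map exists if $f$ is $1$-Lipschitz or if $H$ is separable.

*Proof.* It suffices to find $v_1,v_2,\ldots\in\mathcal X$ with $\bigcup_jF(v_j)=F$. Indeed, by (12) the series $\sum_j2^{-j}v_j$ then converges locally uniformly, and its sum is loose. If $H$ is separable, the Lindelöf property supplies the $v_j$.

Suppose $f$ is $1$-Lipschitz. The function
$$s(x)=\sup_{p\in K}\ \inf_{y\in\partial\Omega}\big(|x-y|-|p-f(y)|\big)$$
is finite and $1$-Lipschitz. If $x\in F$, then some $v\in\mathcal X$ is $\lambda$-Lipschitz on a closed ball $\overline B(x,r)\subset\Omega$, with $\lambda<1$. Hence $|v(x)-f(y)|\le\lambda r+|x-y|-r$ for all $y\in\partial\Omega$, and so $s(x)>0$.

The bounded open sets $A_j=\{x\in\Omega:s(x)>1/j,\ |x|<j\}$ therefore cover $F$. Proposition 5 gives $v_j\in\mathcal X$ with $A_j\subset F(v_j)$. ∎

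**Lemma 7 (slack spreads).** Let $0\le\lambda<1$ and $\delta=(1-\lambda)^2/10$. If $B(a,3r)\subset\Omega$ and some $v\in\mathcal X$ is $\lambda$-Lipschitz on $B(a,r)$, then $B(a,(1+\delta)r)\subset F$.

*Proof.* Rescale so that $r=1$, and put $\sigma=1-\lambda$. The map $v$ is $1$-Lipschitz on $B(a,3)$. Clearly $B(a,1)\subset F$, so let $x$ satisfy $1\le D:=|x-a|<1+\delta$. Set $e=(a-x)/D$ and $p=v(x-\delta e)$. We claim that
$$|p-v(x+\omega)|\le1-\delta^2/2\qquad\text{whenever }|\omega|=1.\tag{13}$$

If $\langle\omega,e\rangle\le-\delta$, then $|\omega+\delta e|^2\le1-\delta^2$, and (13) follows.

Otherwise put $x'=x+\sigma\omega$. Then $|x'-a|^2\le D^2+2D\sigma\delta+\sigma^2$, so $|x'-a|\le1+2\delta+\sigma^2/2$. Compare $x$ and $x'$ with their projections onto $\overline B(a,1)$, which are at most $\sigma$ apart. This gives
$$|v(x)-v(x')|\le\lambda\sigma+3\delta+\sigma^2/2.$$
Consequently
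$$|p-v(x+\omega)|\le\delta+(\lambda\sigma+3\delta+\sigma^2/2)+(1-\sigma)=1-\delta,$$
which proves (13).

By (13), the map equal to $p$ on $B(x,\delta^2/2)$ and to $v$ on $\partial B(x,1)$ is $1$-Lipschitz. Extend it to $\overline B(x,1)$ and substitute it for $v$ there. The result lies in $\mathcal X$ and is constant near $x$. Thus $x\in F$. ∎

## 5. Ribbons

The following planar fact is false on an interval. It is the reason we use ribbons rather than curves.

**Lemma 8.** Let $Q$ be a closed planar rectangle, $Z\subsetneq Q$ a closed subset, and $v:Q\to K$ continuous. Suppose that $Lv\le\lambda$ on $Q\setminus Z$. Suppose also that, for some $\kappa>\lambda\ge 0$ and $\rho>0$,
$$|v(z)-v(z')|\ge\kappa|z-z'|\qquad\text{whenever }z,z'\in Z,\ |z-z'|\le\rho.$$
Then $Z$ is finite.

*Proof.* Choose $\alpha\in(0,\pi)$ with $\kappa\sin(\alpha/2)>\lambda$.

*Claim.* Let $z_1,z_2\in Z$ and $x\in Q\setminus\{z_1,z_2\}$. If $|x-z_1|+|x-z_2|\le\rho$ and $\angle z_1xz_2\ge\alpha$, then $x\in Z$.

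Suppose $x\notin Z$. Replace each $z_i$ by the first point of $Z$ on the segment from $x$ to $z_i$, and then put $l=|x-z_1|+|x-z_2|>0$. We obtain the contradiction
$$\kappa\,l\sin(\alpha/2)\le\kappa|z_1-z_2|\le|v(z_1)-v(z_2)|\le\lambda l.$$
This proves the claim.

Suppose $z$ is an interior point of $Z$, and take the largest closed disc about $z$ contained in $Z$. This disc must touch $\partial Q$. Otherwise, every point just outside it lies in $Q$ and has two short tangent segments to it meeting at an angle of at least $\alpha$, so the claim would enlarge the disc.

It follows that the interior of $Z$ is both open and closed in the interior of $Q$. Since $Z\ne Q$, it is empty.

If two distinct points of $Z$ were less than $\rho$ apart, the claim would put all points of $Q$ near their midpoint in $Z$. Then $Z$ would have interior points. So $Z$ is $\rho$-separated, and hence finite. ∎

**Lemma 9.** Let $\gamma_0:[0,\ell]\to C$ be $\kappa$-Lipschitz, with $\kappa>0$, and let $\zeta>0$. There are a polytope $P\subset C$ and a smooth curve $\gamma$ in the relative interior of $P$ with $|\gamma'|=\kappa$ and $|\gamma-\gamma_0|\le\zeta$. Moreover, $\gamma$ has a smooth unit normal field $\mathbf n$ parallel to the affine hull of $P$.

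*Proof.* Approximate $\gamma_0$ by a piecewise linear interpolant. Let $P$ be the convex hull of its vertices and three noncollinear points of $C$. Let $E$ be the direction space of $P$, so that $2\le\dim E<\infty$. Contract the curve slightly towards a relative interior point of $P$.

Each velocity has norm at most $\kappa$, so it is the midpoint of two vectors of norm $\kappa$ in $E$. Alternating rapidly between these gives a uniformly close polygonal curve of speed $\kappa$. The sphere of radius $\kappa$ in $E$ is connected, so the new velocity can be approximated in $L^1$ by smooth maps into that sphere. Integrating a sufficiently good approximation gives $\gamma$.

Finally, solve $\mathbf n'=-\kappa^{-2}\langle\mathbf n,\gamma''\rangle\gamma'$, starting from a unit vector in $E$ orthogonal to $\gamma'(0)$. This equation preserves $\langle\mathbf n,\gamma'\rangle=0$ and $|\mathbf n|=1$. ∎

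For $0\le\lambda<1$, a **$\lambda$-relaxation** of $u\in\mathcal X$ is a pair $(v,U)$ such that $v\in\mathcal X$, the set $U\subset\Omega$ is nonempty and open, $v=u$ outside $U$, and $Lv\le\lambda$ on $U$.

A **test** is a triple $(a,b,j)$ with $a\ne b$, $[a,b]\subset F$ and $j\ge2$ an integer. A map $u\in\mathcal X$ **passes** this test if the following holds:

> For every $(1-1/j)$-relaxation $(v,U)$ of $u$ with $B(a,1/j)\subset U$, the set $U$ contains a translate $[a,b]+\xi$ with $|\xi|<1/j$.

**Lemma 10.** Let $u$ be loose and let $(a,b,j)$ be a test. For $r>0$ let $V=\{x:\operatorname{dist}(x,[a,b])<r\}$. For every sufficiently small $r$ there are a loose map $u'$ and a number $\varepsilon>0$ such that:

1. $u'=u$ outside $V$, and $|u'-u|\le2r$ everywhere;
2. every $w\in\mathcal X$ with $\sup_V|w-u'|\le\varepsilon$ passes the test.

*Proof.* Put $\lambda=1-1/j$. Since $Lu$ is upper semicontinuous and $[a,b]\subset F(u)$ is compact, we can choose
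$$\lambda<\kappa_-<\kappa<\kappa_+<1$$
so that $[a,b]$ lies in the open set $W=\{x\in\Omega:Lu(x)<\kappa\}$. Let $r$ be small enough that $\overline V\subset W$. Then $u$ is $\kappa$-Lipschitz on the convex set $\overline V$.

*Construction of $u'$.* Put $\ell=|b-a|$ and $e=(b-a)/\ell$, and choose a unit vector $e'\perp e$. Apply Lemma 9 to $\gamma_0(s)=u(a+se)$ with $\zeta=(\kappa_+-\kappa)r/4$. On the rectangle
$$Q=\{a+se+te':0\le s\le\ell,\ |t|\le h\}$$
define
$$g(a+se+te')=\gamma(s)+\kappa t\,\mathbf n(s).$$
Along $t=0$, the derivative of $g$ is $\kappa$ times a linear isometric embedding. So for sufficiently small $h\in(0,r/2]$:

- $g$ takes values in $C$ and is $\kappa_+$-Lipschitz;
- $|g-u|\le2\zeta$ on $Q$;
- for some $\rho>0$, we have $|g(z)-g(z')|\ge\kappa_-|z-z'|$ whenever $|z-z'|\le\rho$.

The last property uses the uniform continuity of $Dg$.

For $z\in Q$ and $y\in\partial V$ we have $|z-y|\ge r/2$, and therefore
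$$|g(z)-u(y)|\le2\zeta+\kappa|z-y|\le\kappa_+|z-y|.$$
By Kirszbraun's theorem there is a $\kappa_+$-Lipschitz map $\overline V\to C$ equal to $g$ on $Q$ and to $u$ on $\partial V$. Substitute it for $u$ to obtain $u'\in\mathcal X$.

Lemma 4, applied on balls in $W$, gives $Lu'\le\kappa_+$ on $W$. Outside $\overline V$ nothing has changed, so $u'$ is loose. Every point of $V$ is within $r$ of $\partial V$, so $|u'-u|\le2r$. This proves (1) of the lemma.

*Existence of $\varepsilon$.* Suppose no $\varepsilon$ works. Then there are $w_k\in\mathcal X$ that converge to $g$ uniformly on $Q$ and fail the test. Let $(v_k,U_k)$ be relaxations witnessing the failures.

The compact sets $Z_k=Q\setminus U_k$ are nonempty, since $[a,b]\not\subset U_k$, and they avoid $B(a,1/j)$. Pass to a subsequence so that $Z_k\to Z$ in the Hausdorff metric. Then $a\notin Z$.

The maps $v_k$ are $1$-Lipschitz on $Q$ and agree with $w_k$ on $Z_k$, so they are uniformly bounded on $Q$. By a diagonal argument, a further subsequence converges weakly at every point of $Q$ to a $1$-Lipschitz map $v$. For $z\in Z$,
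$$|v_k(z)-w_k(z)|\le2\operatorname{dist}(z,Z_k)\to0,$$
so $v=g$ on $Z$. Each point of $Q\setminus Z$ has a convex neighbourhood in $Q$ that lies in $U_k$ for all large $k$. Weak lower semicontinuity of the norm then gives $Lv\le\lambda$ on $Q\setminus Z$.

By Lemma 8, $Z$ is finite. Hence some segment $[a,b]+te'$ with $|t|<\min(h,1/j)$ avoids $Z$. This segment lies in $U_k$ for large $k$, contradicting the choice of $(v_k,U_k)$. ∎

## 6. Passing a dense family of tests

**Lemma 11.** There are families of tests $\mathcal T_1,\mathcal T_2,\ldots$ and numbers $\rho_k>0$ such that:

1. the segments of distinct tests in $\mathcal T_k$ are at distance at least $\rho_k$;
2. for every nondegenerate segment $[a,b]\subset F$, the union $\bigcup_k\mathcal T_k$ contains tests $(a_j,b_j,j)$, for all large $j$, with $a_j\to a$ and $b_j\to b$.

*Proof.* If $H$ is separable, list all tests with endpoints in a countable dense set, and put at most one in each family.

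Otherwise let $\mathfrak m$ be the least cardinality of a dense subset of $H$. Enumerate the pairs of distinct points of such a subset as $(a_\alpha,b_\alpha)$, $\alpha<\mathfrak m$. Recursively choose a unit vector $e_\alpha$ orthogonal to all $a_\beta,b_\beta$ with $\beta\le\alpha$ and to all $e_\beta$ with $\beta<\alpha$. This is possible because the closed span of those vectors has a dense subset of cardinality less than $\mathfrak m$.

Let $\mathcal T_j$ consist of those triples $(a_\alpha+e_\alpha/j,\ b_\alpha+e_\alpha/j,\ j)$ that are tests. For $\beta<\alpha$, the functional $\langle\cdot,e_\alpha\rangle$ equals $1/j$ on the segment indexed by $\alpha$ and $0$ on the one indexed by $\beta$. This gives the first property with $\rho_j=1/j$.

In both cases the second property holds because $F$ is open. ∎

**Proposition 12.** Let $u_0$ be loose and let $\varepsilon_0>0$. There is $u\in\mathcal X$ with $|u-u_0|\le\varepsilon_0$ such that, for every $\lambda<1$ and every $\lambda$-relaxation $(v,U)$ of $u$,
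$$Lv\le\lambda\text{ on all of }\Omega,\qquad\text{and}\qquad U\text{ is dense in }\Omega.$$

*Proof.* **Construction.** We define loose maps $u_k$ inductively. For each $T\in\mathcal T_k$, apply Lemma 10 to $u_{k-1}$ and $T$. This gives a tube $V_T$ of radius $r_T$, a modification on $V_T$, and a tolerance $\varepsilon_T$. Choose $r_T$ so small that:

- $r_T\le\rho_k/3$ and $2r_T\le2^{-k}\varepsilon_0$;
- $2r_T\le2^{-k}\varepsilon_{T'}$ for every tube $V_{T'}$ from an earlier stage that meets $V_T$.

The second condition can be met. The tubes of each stage are uniformly separated, so all earlier tubes form a locally finite family. Hence some neighbourhood of the compact segment of $T$ meets only finitely many of them.

Make all the modifications of stage $k$ simultaneously. Each point has a neighbourhood meeting at most one tube of this stage, so the resulting map $u_k$ lies in $\mathcal X$ and is loose.

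The maps $u_k$ converge uniformly to some $u\in\mathcal X$ with $|u-u_0|\le\varepsilon_0$. For $T\in\mathcal T_k$,
$$\sup_{V_T}|u-u_k|\le\sum_{i>k}2^{-i}\varepsilon_T\le\varepsilon_T.$$
So $u$ passes every test in every $\mathcal T_k$.

**Consequence of the tests.** Let $(v,U)$ be any $\lambda$-relaxation of $u$. Suppose $a\in U$, $b\ne a$ and $[a,b]\subset F$. Take tests $(a_j,b_j,j)$ as in Lemma 11. For large $j$ we have $\lambda\le1-1/j$ and $B(a_j,1/j)\subset U$. Hence $U$ contains segments whose endpoints tend to $a$ and $b$. This proves
$$a\in U,\ [a,b]\subset F\quad\Longrightarrow\quad b\in\overline U\ \text{ and }\ |v(a)-v(b)|\le\lambda|a-b|.\tag{14}$$

**Propagation.** Let $G$ be the interior of $\{x\in\Omega:Lv(x)\le\lambda\}$. Then $U\subset G$, so $(v,G)$ is also a $\lambda$-relaxation of $u$, and (14) applies to it.

Every ball $B\subset F$ that meets $G$ is contained in $G$. Indeed, the first conclusion of (14) shows that $G\cap B$ is dense in $B$. The second conclusion and continuity then show that $v$ is $\lambda$-Lipschitz on $B$.

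Suppose $G\ne\Omega$. Since $\Omega$ is connected, $G$ has a boundary point in $\Omega$. Choose $a\in G$ so close to it that $r=\operatorname{dist}(a,H\setminus G)$ satisfies $B(a,3r)\subset\Omega$. By Lemma 7, the ball $B(a,(1+\delta)r)$ lies in $F$. It therefore lies in $G$, contradicting the definition of $r$. Thus $G=\Omega$.

In particular $F=\Omega$. By (14), every ball in $\Omega$ that meets $U$ lies in $\overline U$. So $\overline U\cap\Omega$ is nonempty, open and closed in $\Omega$, and $U$ is dense. ∎

## 7. Proofs of the theorems

### Proof of Theorem 3

The case $\Lambda=0$ is trivial, so rescale the target to make $\Lambda=1$. Let $v_0\in\mathcal X$ be the given extension, and let $u_0$ be loose (Lemma 6). For $0<t<1$ the map $(1-t)v_0+tu_0$ is loose. By (12), it tends to $v_0$ uniformly on bounded sets as $t\to0$. Apply Proposition 12 to it with $\varepsilon_0=t$, and call the result $u$.

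Suppose that a nonempty open $U\subset\Omega$ has $\operatorname{Lip}(u,\partial U)=\lambda<1$. Replacing $u$ on $\overline U$ by a $\lambda$-Lipschitz extension of $u|_{\partial U}$ gives a $\lambda$-relaxation. So $U$ is dense in $\Omega$, and hence $\partial\Omega\subset\partial U$. Then $\lambda\ge\operatorname{Lip}(f,\partial\Omega)=1$, a contradiction. ∎

### Proof of Theorem 1

Put $\Lambda=\operatorname{Lip}(f,Y)$.

**Case 1: $\dim H\ge2$ and $C$ is not contained in a line.** Each component $\Omega_i$ of $H\setminus Y$ has $\partial\Omega_i\subset Y$. Define $u$ on $\overline{\Omega_i}$ by Theorem 3, with $\Lambda_i=\operatorname{Lip}(f,\partial\Omega_i)$, and set $u=f$ on $Y$. Then $u$ is $\Lambda$-Lipschitz on $Y$ and on each $\overline{\Omega_i}$. Cutting a segment at its first and last points in $Y$ shows that $u$ is $\Lambda$-Lipschitz on $H$.

Let $U\subset H\setminus Y$ be open. Each nonempty set $U_i=U\cap\Omega_i$ satisfies $\partial U_i\subset\partial U$. So on $U_i$,
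$$Lu\le\Lambda_i=\operatorname{Lip}(u,\partial U_i)\le\operatorname{Lip}(u,\partial U).$$
Lemma 4 gives $\operatorname{Lip}(u,\overline U)\le\operatorname{Lip}(u,\partial U)$. The reverse inequality in (1) follows from continuity.

**Case 2: $\dim H\le1$.** Interpolate linearly on the bounded components of $H\setminus Y$, and extend by constants on the unbounded ones. On a bounded component of $U$, the value of $Lu$ is the difference quotient between its two endpoints. On an unbounded component it is $0$. Lemma 4 gives (1).

**Case 3: $C$ is contained in a line.** We may take $f$ to be real-valued. This case is classical. We include the Perron argument of [2, 3, 9, 12] to show that it covers unbounded data and unbounded sets.

An *upward cone* is a function $\phi=c+b|\cdot-z|$, with slope $b\ge0$ and vertex $z$. Its negative is a *downward cone*. For a nonempty open set $W$, say that $\psi$ *exceeds* $\phi$ on $W$ if $\psi>\phi$ in $W$ and $\psi=\phi$ on $\partial W$.

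Suppose a Lipschitz function $\psi$ exceeds an upward cone of slope $b$ on $W$, and the vertex lies outside $W$. Moving from a point of $W$ towards the vertex until reaching $\partial W$ shows that
$$b<\operatorname{Lip}(\psi,H).\tag{15}$$
Consequently, a downward cone cannot exceed an upward cone on $W$ if both vertices lie outside $W$. Indeed, (15) and its version with signs reversed would make each slope smaller than the other.

Call a continuous function a *subsolution* if it exceeds no upward cone on any nonempty open $W\subset H\setminus Y$ omitting the vertex. Equivalently, on all such $W$, an upper bound by the cone on $\partial W$ also holds in $W$.

Let $u$ be the supremum of all $\Lambda$-Lipschitz subsolutions that are at most $f$ on $Y$. This family contains $f(y)-\Lambda|\cdot-y|$ for every $y\in Y$. So $u$ is a $\Lambda$-Lipschitz subsolution extending $f$.

Suppose $-u$ is not a subsolution. Then a downward cone $\psi$ exceeds $u$ on some $W\subset H\setminus Y$ omitting its vertex. By (15), its slope is less than $\Lambda$. Replacing $u$ by $\psi$ on $W$ gives a larger $\Lambda$-Lipschitz extension $\hat u$.

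By maximality, $\hat u$ exceeds an upward cone $\phi$ on some $W'\subset H\setminus Y$ omitting its vertex. Since $u\le\hat u$ and $u$ is a subsolution, we have $u\le\phi<\hat u$ in $W'$. Thus $W'\subset W$ and $\psi$ exceeds $\phi$ on $W'$, which is impossible. So both $u$ and $-u$ are subsolutions.

Now let $U\subset H\setminus Y$ be open and put $\lambda=\operatorname{Lip}(u,\partial U)$. Comparison on $U$ with cones whose vertex is $z\in\partial U$ gives $|u(x)-u(z)|\le\lambda|x-z|$ for all $x\in U$. Comparison on $U\setminus\{x\}$ with cones whose vertex is $x$ then gives (1). Comparison with constants on $H\setminus Y$ shows that $u$ takes values in $C$. ∎

### Proof of Theorem 2

For a Lipschitz map $v$ and an open set $U$, we have $\|Dv\|_{L^\infty(U)}=\sup_ULv$.

For each component $\Omega_i$ of $\Omega$, let $M_i$ be the infimum of $\sup_{\Omega_i}Lv$ over continuous maps $v:\overline{\Omega_i}\to\mathbb R^m$ equal to $g$ on $\partial\Omega_i$. Then $M_i\le\operatorname{Lip}(g,\mathbb R^n)$. The infimum is attained, by Lemma 4 and the Arzelà–Ascoli theorem.

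If $M_i=0$, let $u$ on $\overline{\Omega_i}$ be a minimizer. Otherwise divide the boundary data by $M_i$, so that the corresponding class $\mathcal X$ is nonempty. Apply the separable case of Lemma 6 and then Proposition 12, and multiply the resulting map by $M_i$ to define $u$ on $\overline{\Omega_i}$. Set $u=g$ outside $\Omega$. By Lemma 4 and the cutting argument in Case 1 above, $u$ is Lipschitz on $\mathbb R^n$.

Let $U$ and $v$ be as in the theorem, and suppose $U_i=U\cap\Omega_i$ is nonempty. If $\sup_{U_i}Lv<M_i$, then Lemma 4 shows that $(v/M_i,U_i)$ is a relaxation of $u/M_i$ on $\Omega_i$. Proposition 12 gives $\sup_{\Omega_i}Lv<M_i$, contradicting the definition of $M_i$. Hence
$$\sup_{U_i}Lv\ge M_i\ge\sup_{U_i}Lu.$$
Taking the supremum over $i$ finishes the proof. ∎
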